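\documentclass[a4paper,11pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}\newcommand{\bE}{\mathbb E}
\newcommand{\fa}{\mathfrak a}\newcommand{\fo}{\mathfrak o}\newcommand{\fq}{\mathfrak q}
\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}\newcommand{\cX}{\mathcal X}
\newcommand{\sA}{\mathsf A}\newcommand{\sM}{\mathsf M}\newcommand{\sm}{\mathsf m}
\newcommand{\st}{\mathsf t}\newcommand{\sv}{\mathsf v}
\newcommand{\eps}{\varepsilon}\newcommand{\ph}{\varphi}
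\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\osc}{osc}

\title{The excitation spectrum of two-dimensional Bose gases with hard cores,\\ in and far beyond the Gross--Pitaevskii regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ bosons on the two-dimensional unit torus with an arbitrary repulsive interaction of short range, hard discs included. We prove Bogoliubov's predictions for the ground state energy and the excitation spectrum whenever the scattering length $a$ satisfies $(\log N)^A\le\log(1/a)\le4\pi N$, for all excitation energies up to $N(\log N)^{-A}$. In the Gross--Pitaevskii regime $a\sim e^{-N}$ we obtain the optimal error $O(1/N)$ and a complete expansion of the ground state energy in powers of $1/N$.
\end{abstract}

\section{Introduction}

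The coupling constant of a planar Bose gas is the inverse logarithm of its scattering length. Bogoliubov theory \cite{B} predicts that, when this coupling is small, the low-energy spectrum is that of free phonons and depends on no other feature of the interaction. Caraci, Cenatiempo and Schlein \cite{CCS2} proved this in the Gross--Pitaevskii regime, for compactly supported potentials in $L^3$ and up to errors of order $N^{-1/10+\delta}$. Here we remove their assumptions on the potential, find the optimal error, and extend the result to almost the whole range of scalings between the Gross--Pitaevskii regime and the thermodynamic limit.

Let $\Lambda=\bR^2/\bZ^2$ and $\Lambda_+^*=2\pi\bZ^2\setminus\{0\}$. On $L^2_s(\Lambda^N)$ we consider
\begin{equation}\label{H}
H_N=\sum_{j=1}^N-\Delta_j+\sum_{i<j}v(x_i-x_j),
\end{equation}
defined as a quadratic form, where $v:\bR^2\to[0,\infty]$ is measurable and radial. If $v\ne0$ is supported in $\{|x|\le R\}$, its scattering length $a\in(0,R]$ is determined by the solution $f\ge0$ of $(-2\Delta+v)f=0$ which equals $\log(|x|/a)$ for $|x|\ge R$; see \cite[App.~C]{LSSY}. We set
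\[
b=\frac1{\log(1/a)},\qquad g=4\pi Nb,\qquad \eps(p)=\sqrt{|p|^4+2gp^2}.
\]
Let $E_N$ be the ground state energy, and $0=\lambda_0\le\lambda_1\le\dots$ the eigenvalues of $H_N-E_N$. Let $0=\mu_0<\mu_1\le\dots$ be the finite sums $\sum_{p\in\Lambda_+^*}n_p\eps(p)$ with $n_p\in\{0,1,\dots\}$. Both lists include multiplicities. The parity of a level $\mu_k$ is that of $\sum n_p$, and $\kappa_k\mu_1$ denotes the distance from $\mu_k$ to the levels of the opposite parity; for example, $\kappa_1=1$. Finally, define $\mathfrak e$ by $\sum_{p\in\Lambda_+^*}e^{ipx}/p^2=-\frac1{2\pi}\log|x|+\mathfrak e+O(|x|^2)$, and put
\[
e_{\rm Bog}(g)=-\frac{g^2}4\,\mathfrak e+\frac12\sum_{p\in\Lambda_+^*}\Big[\eps(p)-p^2-g+\frac{g^2}{2p^2}\Big].
\]

\begin{theorem}\label{main}
There are universal constants $A,C,N_0$ with the following property. Let $N\ge N_0$, let $v:\bR^2\to[0,\infty]$ be radial and supported in $\{|x|\le N^{-100}\}$, and suppose that
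\begin{equation}\label{range}
(\log N)^A\le\log(1/a)\le4\pi N .
\end{equation}
\begin{enumerate}[a)]
\item We have $\big|E_N-2\pi bN(N-1)-e_{\rm Bog}(g)\big|\le N^2b^3(\log N)^A$.
\item For every $k\ge1$ with $\mu_k\le N(\log N)^{-A}$,
\[ |\lambda_k/\mu_k-1|\le C\,(b+\mu_k/N)^{1/A}. \]
\item For every $k\ge1$ there are $C_k,N_k$, depending only on $k$, such that for $N\ge N_k$
\[ |\lambda_k/\mu_k-1|\le C_k(\log N)^A\min\{b^{1/2},\,b/\kappa_k\}. \]
\end{enumerate}
\end{theorem}

In the Gross--Pitaevskii regime the logarithms can be removed.

\begin{theorem}\label{GP}
Let $v=e^{2N}V(e^N\cdot)$, where $V:\bR^2\to[0,\infty]$ is radial with scattering length $\fa>0$. Define the $\mu_k$ with $g=4\pi$, and let $c_0=2\pi\log\fa+e_{\rm Bog}(4\pi)$.
\begin{enumerate}[a)]
\item If $V$ has compact support, there are numbers $c_j,d_k$, depending on $V$ only through $\fa$, such that for all fixed $J,k$
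\[
E_N=2\pi(N-1)+\sum_{j=0}^Jc_jN^{-j}+O(N^{-J-1}),\qquad \lambda_k=\mu_k+\frac{d_k}N+o(N^{-1}).
\]
The coefficient $c_1$ is a polynomial of degree exactly two in $\log\fa$. For each level $\mu>0$, the sum $\sum_{k:\mu_k=\mu}d_k$ is a strictly increasing affine function of $\log\fa$. In particular, the error $O(1/N)$ in Bogoliubov's approximation is optimal.
\item If only $\int_{|x|>R_0}V\log^2|x|\,dx<\infty$ for some $R_0$, and $v$ is periodized, then $E_N-2\pi(N-1)\to c_0$ and $\lambda_k\to\mu_k$ for every $k$.
\end{enumerate}
\end{theorem}

\noindent{\it Remarks.}
\begin{enumerate}[i)]
\item For infinite range, $\fa$ is the limit of the scattering lengths of $V1_{\{|x|\le R\}}$, and the condition in Theorem \ref{GP} b) is equivalent to $\fa<\infty$ \cite{LY,LS}. The theorem thus covers all non-negative interactions with finite scattering length, as was expected in \cite[Remark v)]{CCS2}. The constant $c_0$ is the one in \cite[Remark iv)]{CCS2}.
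\item Condition \eqref{range} includes $a=\exp(-N^{1-\kappa})$ for all $0\le\kappa<1$. For a fixed potential at density $\rho$, it allows boxes with up to $\exp(|\log\rho\fa^2|^{c})$ particles. We know of no earlier result on the planar spectrum beyond $\kappa=0$.
\item In the thermodynamic limit, the energy is known to first order by \cite{LY} and to second order by \cite{FGJMO}. The next correction, of the size $N^2b^3$ appearing in part a), was predicted in \cite{MC}. An upper bound on the free energy involving the Bogoliubov dispersion is proved in \cite{HJ}. Condensation in the Gross--Pitaevskii regime was shown in \cite{CCS1}.
\item In three dimensions, see \cite{BBCS} for the spectrum in the Gross--Pitaevskii regime, \cite{BCS,Br} for small $\kappa>0$, and \cite{BCOPS} for an upper bound on the energy of hard spheres. There the energy contains a term of order $(\log N)/N$ \cite{COSS}; by Theorem \ref{GP} no logarithm occurs in the plane. Complete expansions in the mean-field regime were obtained in \cite{BPS}.
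\item We do not reach the thermodynamic limit, where $N\to\infty$ at fixed $\rho$. The lower bound in \eqref{range} is needed to exclude large density fluctuations everywhere in the box at once. The exponent $1/A$ in part b) is not optimized, and the sharper bounds are proved for each fixed $k$.
\end{enumerate}

The proof works in position space and does not use condensation. We first replace $v$ by a weak potential with the same scattering length, in the spirit of \cite{LY,FGJMO}, and show that low-energy states have an almost constant density on small cells. On such configurations we solve the Schr\"odinger equation to very high accuracy by a positive function $e^{NS}$, where $S$ is a polynomial in the empirical density. This is a rigorous version of the Jastrow--Feenberg expansion \cite{Fe}. It turns $H_N-E_N$ into the Dirichlet form of the measure $e^{2NS}$. A two-scale argument, modelled on \cite{GOVW}, reduces this form to one for the cell occupation numbers, whose distribution has almost the Hessian of a Gaussian. Following an idea of E.~Milman \cite{Mi}, we then compare all eigenvalues at once by Caffarelli's contraction theorem.

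Section \ref{sec:reg} contains the reduction to a weak potential and the a priori bound, whose proofs are in the appendices. We construct $S$ in Section \ref{sec:S} and compare with the Gaussian in Section \ref{sec:G}. Section \ref{sec:U} provides accurate approximate eigenvectors, and Section \ref{sec:proof} completes the proofs.

\section{The regularized Hamiltonian}\label{sec:reg}

\begin{prop}\label{univ}
Let $v,v'\ge0$ be radial, supported in $\{|x|\le R\}$ with $R\le N^{-100}$, and have the same scattering length. If the $k$-th eigenvalue of one of the two Hamiltonians \eqref{H} is at most $N^2$, then their $k$-th eigenvalues differ by at most $CN^{12}R^{1/6}$.
\end{prop}

This is proved in Appendix \ref{app:univ}. We fix universal integers $1\ll A_1\ll A_2\ll A_3$, each large in terms of the preceding ones. Throughout, $N$ is large and $\ell$ is an integer with
\[
\ell\ge(\log N)^2,\qquad b\le\ell^{-A_3};\qquad\text{we set}\quad r=e^{-\ell},\quad\eta=\ell^{-A_1}.
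\]
We write $\fo$ for any quantity of size $O(e^{-c\ell})$; this notation absorbs powers of $N$. The symbol $\lesssim$ hides factors $C\ell^C$ with $C$ independent of the $A_i$. The square $[-d/2,d/2]^2$ is denoted by $Q_d$.

Fix a smooth radial probability density $\varrho$, supported in the unit disc, with $\hat\varrho\ge0$. Let $\varrho_r=r^{-2}\varrho(\cdot/r)$ and $c_\varrho=\iint\varrho(x)\varrho(y)\log|x-y|$. For small $\beta$, the equation $f=1+\frac\beta{4\pi}\log|\cdot|*(\varrho f)$ is solved by a convergent Neumann series. Hence the scattering length $a'$ of $\beta\varrho_r$ satisfies
\[
\log(1/a')=\ell+\frac{4\pi}{\beta\int\varrho f}=\ell+\frac{4\pi}\beta-c_\varrho+O(\beta).
\]
Thus $a'=a$ for $\beta=\beta(b)$, where $\beta(b)$ is analytic in $|b|\le c/\ell$ and
\begin{equation}\label{beta}
\beta(b)=4\pi b\,\big(1+(\ell-c_\varrho)b+O(\ell^2b^2)\big).
\end{equation}
Until Section \ref{sec:proof}, $H_N,E_N,\lambda_k$ refer to $v=\beta\varrho_r$. We allow $g\ge1$ to be any number with
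\[
N\beta=g(1+\theta),\qquad|\theta|\le\eta,
\]
and define $\eps$ and $\mu_k$ with this $g$. We put $\xi=g^{-1/2}$ and $h=\eta^2\xi$. Note that $\mu_1$ is of order $1/\xi$.

Tile $\Lambda$ by square cells $c$ of side $s$, where $M=Ns^2\in[\ell^{A_2},2\ell^{A_2}]$. Then $s\le\eta h$. For a configuration $X=(x_j)$, let $n_c(X)$ be the number of particles in $c$. We call $X$ \emph{regular} if $|n_c/M-1|\le100\eta$ for all $c$. Choose $0\le\ph_c^-\le1_c\le\ph_c^+\le1$, equal to $1_c$ at distance more than $\eta^2s$ from $\partial c$, with $|\nabla\ph_c^\pm|\le C/(\eta^2s)$. The function
\[
\Sigma(X)=\max_{c,\pm}\Big|M^{-1}\sum_j\ph_c^\pm(x_j)-1\Big|
\]
satisfies $\Sigma\ge\max_c|n_c/M-1|$ and $|\nabla\Sigma|^2\le C(1+\Sigma)N/(M\eta^2)^2$. The following a priori bound is proved in Appendix \ref{app:barrier}.

\begin{prop}\label{barrier}
If $\psi$ vanishes on $\{\Sigma\le\eta\}$, then $\av{\psi,(H_N-E_N)\psi}\ge s^{-2}\|\psi\|^2$.
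\end{prop}

It will be combined with a standard argument of Agmon type.

\begin{lemma}\label{agmon}
Let $\fq(f)=\int(|\nabla f|^2+W|f|^2)\,dm$ be a non-negative form with eigenvalues $\nu_0\le\nu_1\le\dots$, and let $0<B\le N$. Let $\Xi$ be Lipschitz with $|\nabla\Xi|^2\le\ell^{-4}B$ on $\{\Xi\le3\}$. Assume that $\fq(f)\ge B\|f\|^2$ whenever $f=0$ on $\{\Xi\le1\}$. Then
\[
\fq\ge\tfrac B2\,1_{\{\Xi\ge2\}}-\fo,\qquad\min\{B,\nu_k^D\}\le(1+\ell^{-1})\nu_k+\fo,
\]
where $\nu_k^D$ are the Dirichlet eigenvalues on $\{\Xi<3\}$.
\end{lemma}

\begin{proof}
Let $\phi$ be the normalized ground state of $\fq-\frac B21_{\{\Xi\ge2\}}$, and suppose that its energy is negative. Let $w=e^{\ell\min\{(\Xi-1)_+,1\}}-1$. Testing the eigenvalue equation with $w^2\phi$ gives
\[
\tfrac B2\|w\phi\|^2\le\|\phi\nabla w\|^2\le\ell^{-2}B\|(w+1)\phi\|^2 .
\]
So $\|w\phi\|\le1$ and $\|1_{\{\Xi\ge2\}}\phi\|=\fo$, which proves the first claim. Now apply the IMS formula with a partition of unity that varies on $\{2\le\Xi\le3\}$. The localization error is at most $C\ell^{-4}B1_{\{\Xi\ge2\}}\le\ell^{-1}\fq+\fo$, and the min-max principle gives the second claim.
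\end{proof}

The lemma applies to $H_N-E_N$ with $\Xi=\Sigma/\eta$ and $B=s^{-2}$.

\section{The approximate ground state}\label{sec:S}

Let $\hbar=1/N$. For a finite configuration $X$ of any cardinality, put $\sigma_X=\hbar\sum_j\delta_{x_j}-dx$. A \emph{polynomial} is a finite sum $F(X)=\sum_k\av{f_k,:\!\sigma_X^{\otimes k}\!:}$ with smooth kernels $f_k$ on $\Lambda^k$. The colons mean that terms using the same particle twice are omitted. The expectation of $F$ for the Poisson process of intensity $N(1+\sigma)$ is $\sum_k\av{f_k,\sigma^{\otimes k}}$, and we identify $F$ with this symbol. We write $F\equiv G$ if $F$ and $G$ agree on $N$-particle configurations.

The operator $\Delta=\sum_j\Delta_j$ acts on each kernel as the Laplacian. Let $F^{(j)}(y_1,\dots,y_j)$ be the $j$-th functional derivative of the symbol; then $\hbar^jF^{(j)}$ is the $j$-fold difference obtained by adding particles at $y_1,\dots,y_j$. By the Mecke formula and the Fock space isometry for Poisson processes \cite[Ch.~4 and 18]{LP}, the function $\Gamma(F,G)=N\sum_j\nabla_jF\cdot\nabla_jG$ has the symbol
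\begin{equation}\label{Gamma}
\Gamma(F,G)=\sum_{j\ge1}\frac{\hbar^{j-1}}{(j-1)!}\int\nabla_{y_1}F^{(j)}(y)\cdot\nabla_{y_1}G^{(j)}(y)\prod_{i=1}^j(1+\sigma(y_i))\,dy_i .
\end{equation}
We split $\Gamma=\Gamma_0+\Gamma_1$, with $\Gamma_0(F,G)=\int\nabla F^{(1)}\cdot\nabla G^{(1)}$. As operations on symbols, these make sense for complex $\hbar$.

Let $\cE$ and $\cJ$ act on kernels as the sum, over all variables, of the Fourier multipliers $\eps(p)$ and $(\eps(p)-p^2)(\hat\varrho(rp)-1)$, respectively. Define
\[
\cV=\tfrac g2\av{\sigma,(\varrho_r-1)*\sigma},\qquad S_2=-\tfrac12\av{\sigma,u*\sigma},\qquad\hat u(p)=\frac{g\hat\varrho(rp)}{\eps(p)+p^2}=\frac{\eps(p)-p^2}{2p^2}\hat\varrho(rp),
\]
with $\hat u(0)=0$. On $\Lambda^N$ the potential energy equals $\frac\beta2N(N-1)+N(1+\theta)\cV$. A computation in Fourier space gives
\[
-\Delta-2\Gamma_0(S_2,\cdot)=\cE+\cJ,\qquad-\Delta S_2-\Gamma_0(S_2,S_2)+\cV=\tfrac12\cJ S_2 .
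\]
For $S=S_2+R$ we therefore have
\begin{equation}\label{HJ}
\begin{split}
e^{-NS}H_Ne^{NS}&=\tfrac\beta2N(N-1)+N\big(\cE R-\cN(R)\big),\\
\cN(R)&=\Gamma_0(R,R)+\Gamma_1(S,S)-\cJ(R+\tfrac12S_2)-\theta\cV ,
\end{split}
\end{equation}
where the left side is the local energy of the function $e^{NS}$.

We now introduce norms. For a kernel $f$ on $\Lambda^k$, let $f^*(x)=\sup_{z\in Q_s^k}|f(x+z)|$. Let $w(x)=1+s/(r+|x|)$ and $\mathfrak w=\max_{i<j}w(x_i-x_j)$, with $\mathfrak w=1$ if $k\le1$. Let $\omega_if$ be the supremum of the absolute change of $f$ when $x_i$ is moved by at most $3s$. Put
\[
|f|_\nu=\int(f/\mathfrak w^\nu)^*,\qquad[f]=|f|_0+\max_i|\nabla_if|_1+s^{-1}\max_i|\omega_if|_0 .
\]
Let $P=e^{h^2\Delta}$, and let $P_I$ apply $P$ to the variables in $I\subset\{1,\dots,k\}$; we call these variables smooth. Taking infima over all representations of $F$ as a sum of terms $\av{P_If,\sigma^{\otimes k}}$, we define
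\[
\|F\|_\cX=\inf\sum\ell^k\eta^{|I|}[f],\qquad\|F\|_\cW=\inf\sum\ell^k\eta^{\min\{k,|I|+2\}}|f|_2\le\|F\|_\cX .
\]
If $F$ is translation invariant, averaging shows that the kernels $f$ can be chosen translation invariant. Let $\sigma_p=\int e^{-ipx}\sigma$. We enumerate the monomials $\prod_{p\ne0}(\sigma_p/\ell\eta)^{n_p}$ as $\phi_0=1,\phi_1,\dots$ so that $\cE\phi_i=\mu_i\phi_i$.

The next two lemmas are proved in the subsections below. In the first, $s$ may be any length in $[e^{-\sqrt\ell},h]$.

\begin{lemma}\label{ops}
Let $|\hbar|\le\eta^4s^2$, and let $F,G,W$ have degree at most $\ell$, with $F$ translation invariant.
\begin{enumerate}[i)]
\item $\|\Gamma_0(F,G)\|_\cW\lesssim\eta^{-2}\|F\|_\cX\|G\|_\cX$ and $\|\Gamma_1(F,G)\|_\cW\lesssim\eta^{-1}\|F\|_\cX\|G\|_\cX$.
\item $\|\cJ G\|_\cW\lesssim gr\|G\|_\cX$, $\ \|\cV\|_\cW\lesssim g\eta^2$, and $\|S_2\|_\cX\lesssim\eta^2/\xi$.
\item Let $i<d\le K$ and $\mu_d-\mu_{d-1}\ge\mu_1/K$. There are linear maps $\cG_i,\pi_i$, independent of $s$ and polynomial in $\hbar$, which commute with translations, do not raise the degree, and satisfy
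\[
(\cE-\mu_i)\cG_iW+\pi_iW\equiv W,\qquad\pi_iW=\sum_{j<d}a_j\phi_j,\qquad\xi^{-1}\|\cG_iW\|_\cX+\sum_j|a_j|\lesssim C_K\|W\|_\cW .
\]
\end{enumerate}
\end{lemma}

Let $e=(c,c')$ run over the positively oriented edges between adjacent cells. We write $\partial_c=\partial/\partial n_c$ and $\partial_e=\partial_{c'}-\partial_c$.

\begin{lemma}\label{eval}
Let $s$ be the side of the cells, and let $F$ have degree at most $2\ell$, with homogeneous parts $F_k$. On regular configurations of any cardinality the following holds.
\begin{enumerate}[i)]
\item $|F_k|\le(C/\ell)^k\|F\|_\cX$ and $|F_k|\le(C/\ell)^ke^{3\ell}\|F\|_\cW$. If $j$ factors $\sigma$ in the symbol are replaced by plane waves, the first bound holds with an extra factor $\eta^{-j}$.
\item If $F$ is translation invariant of degree at most $\ell$, then $NF=\bar F(n)+\sum_IY_I$. Here $\bar F$ is a polynomial in $n=(n_c)$, and $I$ runs over sets of at most $\ell$ cells. The function $Y_I$ depends only on the particles in $I$, and consists of sums over at most $\ell$ particle indices. We have
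\[
\sum_{I\ni c}\sup|Y_I|\le CMs\eta^{-1}\|F\|_\cX,\qquad\sup|\partial_e\bar F|\le Cs\eta^{-1}\|F\|_\cX ,
\]
and the matrix $(\sup|\partial_e\partial_c\bar F|)_{e,c}$ has row and column sums at most $Cs\|F\|_\cX/(M\eta^2)$. For $\bar F$, the suprema include complex $n$ with $|n_c/M-1|\le100\eta$.
\end{enumerate}
\end{lemma}

Let $\cT$ denote truncation to degree at most $\ell$. Using Lemma \ref{ops} with $d=1$, define
\begin{equation}\label{iter}
R_0=0,\qquad R_{j+1}=\cG_0\cT\cN(R_j),\qquad R=R_\ell,\qquad e_*=\pi_0\cT\cN(R_{\ell-1}).
\end{equation}

\begin{prop}\label{GS}
For $|\hbar|\le\eta^4s^2$ and $|\theta|\le\eta$ we have $\|R\|_\cX\le\eta^{5/2}/\xi$, $\|S\|_\cX\le\eta/\xi$ and $|e_*|\le g$. For $\hbar=1/N$, the polynomial $S$ is real and translation invariant, and
\[
e^{-NS}H_Ne^{NS}=E_*+\fo,\qquad E_*=\tfrac\beta2N(N-1)-Ne_*,
\]
on every $N$-particle configuration that is regular for some translate of the grid.
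\end{prop}

\begin{proof}
On the ball $\|R\|_\cX\le\eta^{5/2}/\xi$, Lemma \ref{ops} gives $\|\cN(R)\|_\cW\lesssim\eta^3g$, and $\cN$ has Lipschitz constant $\lesssim\eta^{1/2}/\xi$. So $\cG_0\cT\cN$ preserves the ball and contracts it by a factor $1/\ell$. This proves the bounds. Moreover
\[
\cE R-\cN(R)\equiv-e_*+\cT\big(\cN(R_{\ell-1})-\cN(R)\big)-(1-\cT)\cN(R).
\]
By Lemma \ref{eval} i), the last two terms are at most $ge^{3\ell}(C/\ell)^{\ell-1}$. The claim follows from \eqref{HJ}.
\end{proof}

\subsection{Proof of Lemma \ref{ops}}

\emph{Heat kernels.} Let $T_1,\dots,T_k\ge t\ge0$ and $0\le\nu'\le\nu\le2$. We claim that
\begin{equation}\label{heat}
\Big|\prod_ie^{T_i\Delta_i}f\Big|_{\nu'}\lesssim\Big(1+\frac s{r+\sqrt t}\Big)^{\nu-\nu'}|f|_\nu .
\end{equation}
Write $|f|\le B\sum_{i<j}w(x_i-x_j)^\nu$ with $|B|_0=|f|_\nu$, and consider the pair $(1,2)$. Convolutions in the other variables act on $B$ alone and do not increase $|B|_0$. Tile $\bR^4$ by cubes $y+Q_s^2$. On each cube, bound $B$ by its supremum in the first two variables, which increases $|B|_0$ by at most a factor $16$. With the heat kernel $p_T$, it then suffices to show that
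\[
\int_{y+Q_s^2}p_{T_1}(z_1)p_{T_2}(z_2)w(x-z_1+z_2)^\nu dz\le C\ell\,a_y\Big(1+\frac s{r+|x|+\sqrt t}\Big)^\nu,\qquad\sum_ya_y\le C .
\]
We may assume $T_1\ge T_2$. If $T_1\ge s^2$, take the supremum of $p_{T_1}$ over its square, and use that $w^2$ has integral at most $C\ell s^2$ on any square of side $s$. If $T_1\le s^2$, use $p_{T_i}(z)\le2e^{-z^2/8s^2}p_{2T_i}(z)$ and
\[
p_T*(r+|\cdot|)^{-\nu}(x)\le C\ell D^{-\nu},\qquad D=r+|x|+\sqrt T .
\]
The latter holds because $p_T(x-y)\le CD^{-2}$ wherever $r+|y|<D/4$. This proves \eqref{heat}. The bound on $\int w^2$ also shows that integrating out some of the variables increases $|f|_2$ by at most a factor $\lesssim1$.

\smallskip
\emph{Part i).} Take one term from each of $F$ and $G$. The $j$-th summand of \eqref{Gamma} consists of at most $(2\ell^2)^j$ products, in which $j$ variables $y$ are shared. In the shared variables we absorb the operators $P$ into the kernels, by \eqref{heat}. The product is then bounded by $\mathfrak w^2B(y,x)B'(y,x')$, where $B$ is translation invariant, and $|B|_0,|B'|_0$ are $\lesssim$ the brackets of the two kernels. In each variable, $\sup B^*\le s^{-2}\int B^*$. Using this for $y_2,\dots,y_j$, and translation invariance for $y_1$, we get
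\[
|BB'|_0\le|B'|_0\sup_y\int B^*(y,x)\,dx\le s^{-2(j-1)}|B|_0|B'|_0 .
\]
Then we integrate out the $y_i$ that carry no factor $\sigma$. At most $2j$ smooth variables are lost, which costs $\eta^{-2j}$. This gives the bound on $\Gamma_0$. The term with $j=1$ and the factor $\sigma(y_1)$ has a non-smooth variable, so the definition of $\|\cdot\|_\cW$ gains a factor $\eta$. The terms with $j\ge2$ contribute $\sum_j(2\ell^2\eta^{-2})^j(|\hbar|/s^2)^{j-1}\lesssim1$.

\smallskip
\emph{The semigroup.} We have
\begin{equation}\label{bern}
\sqrt{x^2+2gx}=x+\int_0^\infty(1-e^{-xT})\,ge^{-gT}I_1(gT)\,\frac{dT}T,
\end{equation}
where $I_1$ is the modified Bessel function; the measure in this formula is positive with mass $g$. Hence $e^{-t\eps(p)}=\bE e^{-T_tp^2}$ for a random time $T_t\ge t$, and
\[
\bE T_t^{-1/2}=\int_0^\infty e^{-t\sqrt{x^2+2gx}}\frac{dx}{\sqrt{\pi x}}\le C\min\{t^{-1/2},\xi/t\}.
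\]
Recall that $|\nabla p_T|\le CT^{-1/2}p_{2T}$, and that $\omega p_T\le CsT^{-1/2}p_{4T}$ for $T\ge s^2$; for smaller $T$ we use $|\omega_if|_0\le C|f|_0$. With independent times in the different variables, \eqref{heat} gives
\[
[e^{-t\cE}f]\lesssim|f|_2\cdot\begin{cases}s\,t^{-1/2}(r+\sqrt t)^{-1},&t\le s^2,\\1+\min\{t^{-1/2},\xi/t\},&t\ge s^2.\end{cases}
\]
Let $t_*=C_*\xi$, with a universal $C_*$ so large that $\sum_{p\ne0}(1+|p|)e^{2h^2p^2-t_*\eps(p)}\le1/2$. This is possible since $2\xi\eps(p)\ge\xi p^2+|p|$. The integral of the last bound over $t\le2h^2$ is $\lesssim h=\eta^2\xi$, and the factor $\eta^2$ compensates for the difference between the weights in the two norms. For $2h^2\le t\le t_*$ we factor out $P$ in every variable. This at most halves the times, and makes all variables smooth. The integral over these $t$ is $\lesssim\xi$. Thus
\begin{equation}\label{semi}
\int_0^{t_*}\|e^{-t\cE}W\|_\cX\,dt\lesssim\xi\|W\|_\cW .
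\end{equation}

\smallskip
\emph{Part ii).} Since $\mathfrak w$ changes by a bounded factor under shifts of size $r$, convolution with $\varrho_r$ in one variable changes $f$ by at most $Cr[f]$ in $|\cdot|_1$. By \eqref{bern} and \eqref{heat}, the multiplier $\eps-p^2$ has norm $\lesssim g$. This bounds $\cJ$. The bound on $\cV$ follows from $|\varrho_r(x_1-x_2)|_2\le C$. Finally, $S_2=-\int_0^\infty e^{-t\cE/2}e^{t\Delta/2}\cV\,dt$. The part $t\le t_*$ is estimated as in \eqref{semi}. The rest is estimated by summing its Fourier series, using the choice of $t_*$.

\smallskip
\emph{Part iii).} If $p_1,\dots,p_n\ne0$, then $\sigma_0^j\sigma_{p_1}\cdots\sigma_{p_n}\equiv z_{j,n}\,\sigma_{p_1}\cdots\sigma_{p_n}$, where
\[
z_{j,n}=\sum_{i=0}^j\binom ji(-1)^{j-i}\prod_{l=0}^{i-1}\big(1-(n+l)\hbar\big),\qquad z_{j+1,n}=-(n+j)\hbar\,z_{j,n}-j\hbar\,z_{j-1,n}.
\]
By induction, $z_{j,n}$ is divisible by $\hbar^{\lceil j/2\rceil}$, and $|z_{j,n}|\le(4\ell|\hbar|)^{j/2}\le(\eta/2)^j$ for $j+n\le\ell$. Let $\mathcal Z$ perform this replacement in a Fourier series, and let $\Pi$ project onto $\phi_0,\dots,\phi_{d-1}$. Set
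\[
\pi_i=\Pi\mathcal Ze^{-t_*(\cE-\mu_i)},\qquad\cG_i=\int_0^{t_*}e^{-t(\cE-\mu_i)}dt+(\cE-\mu_i)^{-1}(1-\Pi)\mathcal Ze^{-t_*(\cE-\mu_i)} .
\]
The asserted identity is immediate. We have $t_*\mu_i\le C_K$, and the Fourier coefficients of $P_If$ are $\lesssim|f|_2$. By the choice of $t_*$ and the bound on $z_{j,n}$, each variable contributes at most $\ell\eta/2$ through its non-zero modes and $\eta/2$ through its zero mode. The inverse is at most $K/\mu_1$ on the range of $1-\Pi$. Together with \eqref{semi}, this proves the estimates. \qed

\subsection{Proof of Lemma \ref{eval}}

By inclusion--exclusion, $:\!\sigma_X^{\otimes k}\!:$ is a sum over the permutations of $\{1,\dots,k\}$ of tensor products, with one factor per cycle. A fixed point contributes $\sigma_X$, and a cycle of length $j\ge2$ contributes $-(-\hbar)^j\sum_l\delta_{x_l}^{\otimes j}$. Split each factor into its restrictions $\sigma_c^{(j)}$ to the sets $c^j$. These have total variation at most $3s^{2j}M^{1-j}$, and $\sigma_c^{(1)}$ has total mass $O(\eta s^2)$.

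In a term $\av{P_If,:\!\sigma_X^{\otimes k}\!:}$, move $P_I$ onto the measures, and bound $|f|$ by the average of $f^*$ over a cube of side $s$. Each factor is then dominated by a density that does not depend on $X$. Summed over $c$, these densities are at most $C^jM^{1-j}$. For a fixed point in $I$ the sum is at most $C\eta$, since
\[
|P\sigma_c^{(1)}|\le C(\eta+s/h)\,p_{4h^2}*1_c .
\]
An index that is not fixed has at most $k$ possible images and carries a factor $CM^{-1/2}$, and $kM^{-1/2}\le\eta$. So the sum of all majorants is at most $C^k\eta^{|I|}|f|_0$. This proves i), because $|f|_0\le(2/r)^2|f|_2$, and a plane wave is dominated by the density $1$.

To define $\bar F$, replace each $\sigma_c^{(j)}$ by the uniform measure on $c^j$ with the same mass. This mass is affine in $n_c$, and the same majorants apply, also for complex $n$. The function $Y_I$ collects the differences between the original and the new terms that involve exactly the cells in $I$. Telescope such a difference over the factors. One factor then has mass zero, so that $f$ can be replaced by its oscillation in these $j$ variables, whose $|\cdot|_0$-norm is at most $C^js[f]$. At most one power of $\eta$ is lost. Similarly, $\partial_c$ pins one factor to the cell $c$, at a relative cost $C/(M\eta)$. The derivative $\partial_e$ produces the difference of two pinned factors of equal mass on adjacent cells, and gains a further factor $s$. All majorants are invariant under the translations of the grid, so fixing one cell or edge gains a factor $Cks^2$. Since $Ns^2=M$, this proves ii). \qed

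\section{Comparison with a Gaussian measure}\label{sec:G}

This section is devoted to the following result.

\begin{prop}\label{comp}
We have $E_N=E_*+\fo$, and $\lambda_k=(1+O(1/\ell))\mu_k$ whenever $\mu_k\le s^{-2}\ell^{-2}$.
\end{prop}

Let $d\sm=e^{2NS}dX$ and $\cQ(F)=\int|\nabla F|^2d\sm$; norms of functions of $X$ are taken in $L^2(\sm)$. If $F$ is supported on configurations that are regular for some translate of the grid, Proposition \ref{GS} gives
\begin{equation}\label{gsr}
\av{e^{NS}F,(H_N-E_*)e^{NS}F}=\cQ(F)+\fo\|F\|^2 .
\end{equation}
Lemma \ref{agmon} with $k=0$ now shows that
\begin{equation}\label{lowerE}
E_*\le E_N+\fo .
\end{equation}

We shall use the following fact. Consider a probability measure proportional to $e^{-\Theta}\prod_i\nu_i$ on a finite product space, such that $\osc_i\Theta\le1$ and $\sum_{j\ne i}\osc_i\osc_j\Theta$ is small, uniformly in $i$. Here $\osc_i$ is the largest change caused by the $i$-th variable, and $\osc_i\osc_j$ the largest mixed difference. Then Dobrushin's condition holds, and \cite[Thm.~2.1]{Wu} gives
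\begin{equation}\label{dob}
\Var F\le C\sum_i\bE\Var_{\nu_i}F .
\end{equation}
If the matrix $(\|\Var_{\nu_i}G_e\|_\infty^{1/2})_{i,e}$ has row and column sums at most $\delta$, then \eqref{dob} and the Schur test give $\Var(\sum a_eG_e)\le C\delta^2\sum a_e^2$. By duality,
\begin{equation}\label{bessel}
\sum_e|\Cov(F,G_e)|^2\le C\delta^2\Var F .
\end{equation}

\subsection{The law of the occupation numbers}

Let $D_\kappa$ be the set of real vectors $n$ with $\sum n_c=N$ and $|n_c/M-1|<\kappa\eta$ for all $c$. Let $\bar\sm(n)$ be the $\sm$-measure of $\{n(X)=n\}$. By Lemma \ref{eval},
\begin{equation}\label{Y}
2NS=2\bar S(n)+\sum_IY_I,\qquad\sum_{I\ni c}\sup|Y_I|\le\alpha:=CMs/\xi\le M^{-3}.
\end{equation}
For $p\in\Lambda_+^*\cap(-\pi/s,\pi/s]^2$, define the Fourier multipliers on the grid
\[
\hat p^2=\frac4{s^2}\sum_{i=1}^2\sin^2\frac{sp_i}2,\qquad\sA(p)=1+2\sum_{q\in p+2\pi s^{-1}\bZ^2}\hat u(q)\prod_{i=1}^2\operatorname{sinc}^2\frac{sq_i}2 .
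\]
The terms with $q\ne p$ are non-negative and add up to $O(gs^4p^2)$. Hence
\begin{equation}\label{A}
\sA\ge1,\qquad\hat p^2\sA(p)\ge c\,\eps(p),\qquad\hat p^2\sA(p)=(1+O(s^2p^2))\,\eps(p).
\end{equation}
Let $\partial$ map functions on edges to functions on cells, by $\partial1_e=1_{c'}-1_c$. Then $\partial\partial^T=s^2\hat p^2$. Put $L=\ell^3$.

\begin{lemma}\label{Phi}
There is an entire function $-\Phi+\sum_c\log\Gamma(n_c+1)$ of $n$, invariant under the translations of the grid, such that $\bar\sm=(1+\fo)e^{-\Phi}$ at the integer points of $D_{50}$. On $D_{50}$,
\begin{equation}\label{Phi1}
|\partial_e\Phi|\le C\eta,\qquad\sum_{e'}\sup|\partial_e\partial_{e'}\Phi|\le C/M,\qquad\Phi''=(1+O(1/\ell))\,\sA/M,
\end{equation}
the last in the sense of forms on vectors with zero sum. The first bound also holds at $n+t\,\partial1_e$ for complex $|t|\le3L$. (Here $\Gamma$ is Euler's function.)
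\end{lemma}

\begin{proof}
We have $\bar\sm(n)=N!\,s^{2N}\prod_c(n_c!)^{-1}e^{2\bar S(n)}\,\bE e^{\sum Y_I}$, where the particles are independent and uniform in their cells. By \cite[Sect.~9.3--9.4]{FMN}, the joint cumulant of $Y_{I_1},\dots,Y_{I_j}$ is at most $2^{j-1}\prod\sup|Y_{I_l}|$ times the number of spanning trees of the intersection graph of $I_1,\dots,I_j$. By \eqref{Y} and Cayley's formula, the terms of order $j$ in the cumulant series that involve a given cell have total size at most $(C\ell\alpha)^j$. So the series converges to $\log\bE e^{\sum Y_I}$. Let $\mathcal C(n)$ be its truncation to $j\le\ell$; the remainder is $\fo$. Define $\Phi$, up to the additive constant, as $\sum_c\log\Gamma(n_c+1)-2\bar S-\mathcal C$.

Each term of $\mathcal C$ is a polynomial of degree at most $\ell^2$ in at most $\ell^2$ of the $n_c$. It is bounded as above at all integer points of the box $|n_c-M|\le99\eta M$. By Markov's inequality for polynomials, a derivative increases the supremum over this box by at most a factor $C\ell^4/(\eta M)\le\ell^{-6}$. Hence the supremum over the box is at most twice that over its integer points, and Taylor's formula extends the bounds to the complex points in the statement. Thus $\mathcal C$ contributes at most $\ell^C\alpha$ to the first derivatives and to the row sums of the Hessian.

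The first two bounds in \eqref{Phi1} now follow from Stirling's formula and Lemma \ref{eval} ii). The Gamma functions have the Hessian $(1+O(\eta))/M$, and $-2\bar S_2$ has the Hessian $(\sA-1)/M$. Let $K$ be the compression of $\bar R''$ to vectors with zero sum. The Schur test gives $\|s|\hat p|K\|\le C s\eta^{1/2}/(M\xi)$. The symmetric matrix $|\hat p|^{1/2}K|\hat p|^{1/2}$ is similar to $|\hat p|K$. So, by \eqref{A},
\[
\pm K\le C\eta^{1/2}(M\xi|\hat p|)^{-1}\le\sA/(\ell M). \qedhere
\]
\end{proof}

Next we make the occupation numbers continuous. Independent noise in each cell would destroy the small fluctuations at long wavelengths, so we add noise to the currents along the edges. Let $\gamma$ be the probability density proportional to $\cos^{2\ell}(\pi t/2L)$ on $[-L,L]$, and let $\zeta=(\zeta_e)$ be independent variables with this density. Fix an integer vector $n^0$ with sum $N$, and put $n(y)=n^0+\partial y$ for $y\in\bR^{\rm edges}$. We regard $y$ modulo the lattice $\mathcal L$ of integer vectors in $\ker\partial$. Then integer vectors $J$ correspond bijectively to integer vectors $n$ with sum $N$. If $n(J)$ has the weight $e^{-\Phi}$, then $y=J+\zeta$ has the density
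\[
\tilde\sm(y)=\sum_{J}e^{-\Phi(n(J))}\prod_e\gamma(y_e-J_e).
\]

\begin{lemma}\label{Phit}
Let $e^{-\tilde\Phi(n)}=\bE e^{-\Phi(n-\partial\zeta)}$. For $n(y)\in D_{40}$ we have $\tilde\sm(y)=(1+\fo)e^{-\tilde\Phi(n(y))}$, and on $D_{40}$ we have $\tilde\Phi''=(1+O(1/\ell))\sA/M$.
\end{lemma}

\begin{proof}
We replace the sums over $J_e$ by integrals, one edge at a time. By Bernstein's inequality for $\gamma$ and Cauchy's estimates for $e^{-\Phi}$, the $\ell$-th derivative of the summand in $J_e$ has $L^1$-norm at most $C\sqrt\ell\,(C\ell/L)^\ell$ times the integral. By Poisson summation, each replacement causes a relative error $\fo$.

Next, $\tilde\Phi''(a,a)=\bE\Phi''(a,a)-\Var(\Phi'a)$, for the law of $\zeta$ tilted by $e^{-\Phi(n-\partial\zeta)}$. By \eqref{Phi1}, this law satisfies \eqref{dob}. The density $\gamma$ is unimodal, so its Poincar\'e constant is at most $CL^2$. Since $\Phi''\ge0$ and $\|\partial^T\Phi''\partial\|\le C/M$,
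\[
\Var(\Phi'a)\le CL^2\,\bE|\partial^T\Phi''a|^2\le CL^2M^{-1}\,\bE\Phi''(a,a). \qedhere
\]
\end{proof}

\subsection{Transfer of the Dirichlet form}

For a function $f$ of $y$, let $\tilde\cQ(f)=N\int|\nabla_yf|^2e^{-\tilde\Phi}dy$ and $\|f\|^2=\int|f|^2e^{-\tilde\Phi}dy$.

We call $X$ \emph{even} if, after every cell $c$ is divided into $\eta^{-6}$ equal squares, each of them contains $(1\pm\eta^2)\eta^6n_c$ particles. By \eqref{Y}, given $n\in D_{50}$, the law of the particles in one cell is within a factor $e^{\pm2\alpha}$ of the uniform one. By Chernoff's bound, $X$ is even with conditional probability at least $1-e^{-\ell^3}$. If $X$ is even and $n\in D_\kappa$, then $\Sigma\le(\kappa+\frac12)\eta$, and the occupation numbers for every translated grid lie in $D_{\kappa+1}$.

\begin{lemma}\label{transfer}
\begin{enumerate}[a)]
\item There is a linear map $F\mapsto f$, from symmetric functions supported in $\{\Sigma\le3\eta\}$ to functions of $y$ supported in $\{n(y)\in D_4\}$, with
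\[ \tilde\cQ(f)\le(1+C/\ell)\cQ(F),\qquad\|f\|\ge(1-\fo)\|F\|-Cs\cQ(F)^{1/2}. \]
\item There is a bounded linear map $f\mapsto F$, from functions of $n(y)$ supported in $D_{10}$ to symmetric functions to which \eqref{gsr} applies, with $\|F\|\le2\|f\|$ and
\[ \cQ(F)\le(1+C/\ell)\tilde\cQ(f)+\fo\|f\|^2,\qquad\|F\|\ge(1-\fo)\|f\|-Cs\tilde\cQ(f)^{1/2}. \]
If $f=0$ on $D_3$, the last bound holds with $\|1_{\{\Sigma\ge2\eta\}}F\|$ on the left.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta_j^zF$ be the change in $F$ when particle $j$ is moved by $z$. With the unit vectors $\mathbf e_1,\mathbf e_2$, put
\[
\cS(F)=s^{-2}\sum_{j,i}\|\delta_j^{s\mathbf e_i}F\|^2,\qquad\mathcal R(F)=s^{-2}\sum_j\int_{|z|\le2s}\|\delta_j^zF\|^2dz .
\]
By \eqref{Y} and Lemma \ref{eval}, such moves change $e^{2NS}$ by a factor $1+O(\eta)$. Hence $\cS(F)\le(1+C\eta)\cQ(F)$ and $\mathcal R(F)\le Cs^2\cQ(F)$. If $F$ depends only on $n$, and $\nabla_eF=F(n+\partial1_e)-F(n)$, then
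\begin{equation}\label{SF}
\cS(F)=(1+O(\eta))\,N\sum_ne^{-\Phi(n)}\sum_e|\nabla_eF|^2,\qquad\mathcal R(F)\le Cs^2\cS(F).
\end{equation}

\emph{Step 1: conditioning on $n$.} Let $F$ be supported in $\{n\in D_{20}\}$, and let $\bar F(n)=\bE_nF$ be its conditional expectation under $\sm$. We claim that
\begin{equation}\label{step1}
\|F-\bar F\|^2\le C\mathcal R(F),\qquad\cS(\bar F)^{1/2}\le(1+\eta)\cS(F)^{1/2}+\eta s^{-1}\|F-\bar F\| .
\end{equation}
Given $n$, assign the particle labels to the cells. By \eqref{Y}, inequality \eqref{dob} applies with the cells as sites. The Efron--Stein inequality inside each cell gives the first claim.

For an edge $e=(c,c')$ in direction $\mathbf e_i$, pick a label $j$ in $c$. Let $G_e$ be the ratio of the values of $e^{\sum Y_I}$ after and before moving $j$ by $s\mathbf e_i$, normalized by $\bE_nG_e=1$. Then
\[
\nabla_e\bar F=\bE_n\big[G_e\,\delta_j^{s\mathbf e_i}F\big]+\Cov_n(F,G_e).
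\]
We have $G_e=1+O(\alpha)$, and \eqref{bessel} applies with $\delta=C\ell\alpha$. Take the $\ell^2$-norm in $(n,e)$ with the weight $s^{-2}n_c\bar\sm(n)$. The symmetry of $F$ and the bound $\sqrt M\ell\alpha\ll\eta$ give the second claim.

\emph{Step 2: conditioning on $y$.} Given $y$, the law of $J$ is proportional to $e^{-\Phi}\prod\gamma(\zeta_e)$, where $\zeta=y-J$. Let $f(y)=\bE_y\bar F$. By \eqref{Phi1}, \eqref{dob}, the unimodality of $\gamma$ and \eqref{SF},
\begin{equation}\label{vary}
\int\Var_y\bar F\;\tilde\sm\,dy\le CL^2\cS(\bar F)/N\le Cs^2\cS(\bar F).
\end{equation}
Let $\gamma_1=\gamma1_{[-L/2,L/2]}$, and define $\rho$ by $\gamma'(t)=\gamma_1(t+1)-\gamma_1(t)+\gamma(t)\rho(t)$. For $|t|\le L/2-1$ we have $|\rho|\le C\ell^2/L^2$, and elsewhere $\gamma\rho^2\le C\gamma(0)2^{-\ell}$. So $\rho(\zeta_e)$ has second moment at most $C\ell^4/L^4$. Now $\partial f/\partial y_e=\Cov_y(\bar F,\gamma'(\zeta_e)/\gamma(\zeta_e))$. Summation by parts in $J_e$ gives
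\[
\frac{\partial f}{\partial y_e}=\bE_y\big[\chi_eG_e\nabla_e\bar F\big]+\Cov_y\big(\bar F,\chi_e(G_e-1)+\rho(\zeta_e)\big),
\]
where now $G_e=e^{-\nabla_e\Phi}=1+O(\eta)$ and $\chi_e=1_{\{|\zeta_e|\le L/2\}}$. By \eqref{Phi1}, inequality \eqref{bessel} applies with $\delta=C(\eta+\ell^2/L^2)\le C/(\ell L)$. With \eqref{SF}, \eqref{vary} and Lemma \ref{Phit} we find $\tilde\cQ(f)\le(1+C/\ell)\cS(\bar F)$. Together with \eqref{step1} and \eqref{vary}, this proves a).

\emph{Step 3: the reverse direction.} Given $f$, let $F_0(n)=\bE f(n+\partial\zeta)$. Write $\nabla_eF_0$ as an average of $\partial_ef$. Jensen's inequality, \eqref{SF} and Lemma \ref{Phit} give $\cS(F_0)\le(1+C\eta)\tilde\cQ(f)$. The Poincar\'e inequality for $\zeta$ gives $\|F_0\|^2\ge(1-\fo)\|f\|^2-Cs^2\tilde\cQ(f)$. If $f=0$ on $D_3$, then $F_0$ is supported in $\{\Sigma\ge2\eta\}$.

It remains to smooth $F_0$ as a function of $X$. Let $F_1$ be its restriction to even configurations, so that $\|F_1-F_0\|=\fo\|F_0\|$. For $\tau\in Q_s$, let $F^\tau$ be the conditional expectation of $F_1$ given the occupation numbers of the grid translated by $\tau$. Step 1 applies to this grid. With \eqref{SF} we get
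\[
\|F^\tau-F_0\|\le Cs\cS(F_0)^{1/2}+\fo\|F_0\|,\qquad\cS(F^\tau)\le(1+C\eta)\cS(F_0)+\fo\|F_0\|^2 .
\]
Let $F$ be the average of $F^\tau$ over $\tau\in Q_s$. In one variable, suppose that $f^\tau$ is constant on the intervals of the grid $\tau+s\bZ$. Then the average of $f^\tau$ equals $s^{-1}\int_{x-s}^x\phi$, where $\phi(y)$ is the value of $f^{y\bmod s}$ on $[y,y+s)$. The squared $L^2$-norm of its derivative is therefore the average of $s^{-2}\|f^\tau(\cdot+s)-f^\tau\|^2$. Applying this to each coordinate of each particle gives $\cQ(F)\le(1+C\eta)\sup_\tau\cS(F^\tau)$, which proves b).
\end{proof}

\subsection{Proof of Proposition \ref{comp}}

The $y$-space is the orthogonal product of the hyperplane $\{\sum n_c=N\}$, identified with $(\ker\partial)^\perp$, and the torus $\ker\partial/\mathcal L$. The weight is constant on the torus. Let $\vartheta\in\ker\partial$ be a non-zero vector of the dual lattice. Either $\vartheta$ has a non-zero integer circulation around some plaquette, or it is a constant field with non-zero integer circulation around $\Lambda$. In both cases $|\vartheta|\ge1/2$. So the torus contributes no non-zero eigenvalue below $\pi^2N$, and can be ignored.

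On the convex set $D_{40}$, the function $\tilde\Phi-\av{n-M,\sA(n-M)}/2M$ has a Hessian of norm $O(1/\ell)$ for the scalar product $\sA/M$. By Wells' extension theorem \cite[Sect.~3]{ALM}, which loses only a universal factor in the Lipschitz constant of the gradient, it extends from $D_{20}$ to the hyperplane with the same property. We mollify the extension, changing it by $\fo$ on $D_{20}$, and average it over the translations of the grid. From now on $\tilde\Phi$ is the resulting smooth function, with $\tilde\Phi''=(1+O(1/\ell))\sA/M$ everywhere. Let $\nu_k$ be the eigenvalues of $\tilde\cQ$ on the hyperplane.

We use Caffarelli's theorem \cite{Ca} in the form given in \cite[Sect.~4]{CP}: if $V''\le B$ and $W''\ge K^{-2}B$ for a positive matrix $B$, then a $K$-Lipschitz map pushes the normalized measure $e^{-V}$ to $e^{-W}$. Composition with this map compares all min-max values \cite{Mi}. We apply it in both directions, between $e^{-\tilde\Phi}$ and the Gaussian with Hessian $\sA/M$. For the Gaussian, $\tilde\cQ$ is an Ornstein--Uhlenbeck form whose frequencies are the non-zero eigenvalues $\hat p^2\sA(p)$ of $N\partial^T\sA\partial/M$. By \eqref{A},
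\begin{equation}\label{nu}
\nu_k=(1+O(1/\ell))\mu_k\qquad\text{if }\mu_k\le s^{-2}\ell^{-1}.
\end{equation}
Each $n_c$ has mean $M$, and $\tilde\Phi''\ge c/M$. By Gaussian concentration, the complement of $D_{1/2}$ has probability at most $Cs^{-2}e^{-c\eta^2M}$. By Lemma \ref{Phit} it follows that
\begin{equation}\label{conc}
\sm(n\in D_4\setminus D_1)\le e^{-\ell^3}Z,\qquad Z:=\sm(n\in D_1).
\end{equation}

To use Lemma \ref{transfer} b), we must localize in $D_{10}$. Let $\Xi=\max_c|n_c/M-1|/(3\eta)$, and let $\nabla$ denote $\sqrt N\nabla_y$ for the rest of this proof. Then $|\nabla\Xi|^2\le CN/(M\eta)^2$. By Lemma \ref{transfer} b), \eqref{gsr}, \eqref{lowerE} and the first bound of Lemma \ref{agmon} for $H_N$,
\begin{equation}\label{shell}
\tilde\cQ(f)\ge2B\|f\|^2\quad\text{if $f$ is supported in }\{1\le\Xi\le3\},\qquad B=cs^{-2}.
\end{equation}
We claim that the lowest Dirichlet eigenvalue $\nu$ on $\{\Xi>1\}$ is at least $B$. Suppose not, and let $\phi$ be the normalized eigenfunction. Let $w=e^{\ell\min\{(3-\Xi)_+,1\}}-1$. By \eqref{shell},
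\[
\tfrac12\tilde\cQ(w\phi)\le\tilde\cQ(w\phi)-\nu\|w\phi\|^2=\|\phi\nabla w\|^2\le\ell^{-2}B\|(w+1)\phi\|^2 .
\]
Hence $\tilde\cQ(w\phi)\le B$, and $\|1_{\{\Xi\le2\}}\nabla\phi\|=\fo$. Differentiate the eigenvalue equation and test it with $\chi^2\nabla\phi$, where $\chi=\min\{(2\Xi-3)_+,1\}$. The Hessian of $\tilde\Phi$ with respect to $\nabla$ is at least $c\mu_1$, so
\[
\nu\|\chi\nabla\phi\|^2\le\tilde\cQ(\chi\nabla\phi)\le(\nu-c\mu_1)\|\chi\nabla\phi\|^2+\big\||\nabla\chi|\nabla\phi\big\|^2 .
\]
The last term is $\fo$. It follows that $\nu=\|\nabla\phi\|^2=\fo$. But $\phi$ vanishes on a set of probability at least $1/2$, so $\nu\ge\nu_1/2\ge c\mu_1$. This contradiction proves the claim.

By Lemma \ref{agmon}, the Dirichlet eigenvalues on $D_9$ also satisfy \eqref{nu}, up to $\fo$. Lemma \ref{transfer} b), \eqref{gsr} and the min-max principle give
\[
E_N+\lambda_k\le E_*+(1+C/\ell)\mu_k+\fo\qquad\text{if }\mu_k\le s^{-2}\ell^{-2}.
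\]
For $k=0$, with \eqref{lowerE}, this shows $E_N=E_*+\fo$. It also gives the upper bound on $\lambda_k$. For the lower bound, apply Lemma \ref{transfer} a) to the span of the first $k+1$ Dirichlet eigenfunctions of $H_N$ on $\{\Sigma<3\eta\}$, divided by $e^{NS}$. Lemma \ref{agmon} then gives $\nu_k\le(1+C/\ell)\lambda_k+\fo$. \qed

\section{Approximate eigenvectors}\label{sec:U}

Fix $k$; in this section constants may depend on $k$. Since $\eps(p)\ge\mu_1|p|/2\pi$, the number of levels below $(k+1)\mu_1$ is bounded uniformly in $g$. We can thus choose $k<d\le C_k$ with $\mu_d-\mu_{d-1}\ge\mu_1/C_k$.

The generator of $\cQ$ is $-\Delta-2\Gamma(S,\cdot)=\cE+\cP$, where
\[
\cP=\cJ-2\Gamma_0(R,\cdot)-2\Gamma_1(S,\cdot),\qquad\|\cP F\|_\cW\lesssim\eta^{1/2}\xi^{-1}\|F\|_\cX .
\]
We look for polynomials $U_i=\phi_i+U_i'$, $i<d$, and a matrix $\sM=\operatorname{diag}(\mu_i)+\sM'$. Starting from $U'=0$ and $\sM'=0$, we iterate $\ell$ times the map
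\begin{equation}\label{iter2}
U_i'\leftarrow\cG_i\cT W_i,\qquad\sum_j\phi_j\sM'_{ji}\leftarrow-\pi_i\cT W_i,\qquad W_i=-\cP U_i+\sum_jU_j'\sM'_{ji}.
\end{equation}
By Lemma \ref{ops}, this map preserves the ball $\max_i\|U_i'\|_\cX+\xi\|\sM'\|\le\eta^{1/4}$ and contracts it by a factor $1/\ell$. As in Proposition \ref{GS}, we get
\begin{equation}\label{quasi}
(\cE+\cP)U_i=\sum_{j<d}U_j\sM_{ji}+\fo
\end{equation}
on regular $N$-particle configurations.

\begin{prop}\label{ritz}
The numbers $\lambda_0,\dots,\lambda_{d-1}$ are the eigenvalues of a matrix $\sM+\fo$.
\end{prop}

\begin{proof}
Let $\chi$ be a Lipschitz function of $\Sigma$, equal to $1$ for $\Sigma\le2\eta$ and to $0$ for $\Sigma\ge3\eta$. Define $\Psi:\mathbb C^d\to L^2_s(\Lambda^N)$ by $\Psi a=Z^{-1/2}\chi e^{NS}\sum a_iU_i$. By \eqref{conc} and the bound on non-even configurations, the support of $\nabla\chi$ has measure at most $Ce^{-\ell^3}Z$. A kernel satisfies $\sup(|f|+|\nabla_if|)\le Cr^{-1}s^{-2\ell}[f]$, so $S$, the $U_i$ and their gradients are everywhere at most $e^{\ell^2}$. Hence \eqref{quasi} and Propositions \ref{GS} and \ref{comp} give
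\begin{equation}\label{res}
\big\|(H_N-E_N+1)^{-1/2}\big((H_N-E_N)\Psi-\Psi\sM\big)\big\|=\fo .
\end{equation}

We claim that $\|\Psi a\|\ge N^{-C}|a|$. Let $F=\sum a_lU_l$ with $\max|a_l|=|a_i|=1$, and let $p_1,\dots,p_j$ be the momenta in $\phi_i$. Since they are non-zero,
\[
\int F(y_1,\dots,y_j,x_{j+1},\dots,x_N)\prod_le^{ip_ly_l}dy=\hbar^j\,\frac{\partial^jF}{\partial\sigma_{p_1}\cdots\partial\sigma_{p_j}}(x_{j+1},\dots,x_N).
\]
If $n(X)\in D_1$, this has modulus at least $\frac12(\hbar/\ell\eta)^j$. Indeed, $\phi_i$ contributes at least $(\hbar/\ell\eta)^j$, and by Lemma \ref{eval} i) all other contributions are smaller by a factor $C/\ell$.

We next compare the weights of $X$ and $(y,x_{j+1},\dots,x_N)$. There are at most $N^C$ integer vectors $m$ with zero sum and $\sum|m_c|\le2j$. By \eqref{conc} and Markov's inequality, $\bar\sm(n+m)\le N^C\bar\sm(n)$ for all these $m$, on a subset of $\{n\in D_1\}$ of measure at least $Z/2$. By \eqref{A} the entries of $\sA$ are $O(\ell)$, so $\Phi(n+m)+\Phi(n-m)-2\Phi(n)\le1$. On this subset, therefore, also $\bar\sm(n+m)\ge N^{-C}\bar\sm(n)$. By \eqref{Y} and the definition of $\Phi$, moving $x_1,\dots,x_j$ to arbitrary positions then decreases $e^{2NS}$ by at most a factor $N^C$. If $X$ is even, $\chi=1$ after the move. Integrating over these $X$ and over $y$ proves the claim.

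Let $\Pi_d$ project onto the first $d$ eigenvectors of $H_N$. By Proposition \ref{comp}, $\|\sM\|\le(1-c)\lambda_d$. So \eqref{res} implies $\|(1-\Pi_d)\Psi\|=\fo$. Thus $\Pi_d\Psi$ has an inverse of norm at most $N^C$, and it conjugates $(H_N-E_N)\Pi_d$ to $\sM+\fo$.
\end{proof}

Let $e_*^\circ$ and $\sM^\circ$ be obtained by omitting $\cJ$ in \eqref{iter} and \eqref{iter2}. Both iterations are contractions, so Lemma \ref{ops} ii) shows that $e_*^\circ=e_*+\fo$ and $\sM^\circ=\sM+\fo$. The new quantities are polynomials in $(\hbar,\theta)$, whose coefficients depend only on $g$ and $\ell$. We may therefore estimate them with the norms for $s=h$. This gives
\begin{equation}\label{disc}
|e_*^\circ|\le g,\qquad\|\sM^\circ-\operatorname{diag}(\mu_i)\|\le\mu_1\qquad\text{for complex }|\hbar|\le\hbar_0:=\eta^8/g,\quad|\theta|\le\eta .
\end{equation}

\begin{lemma}\label{taylor}
Let $\theta=\theta(\hbar)$ be analytic for $|\hbar|\le\hbar_0$, with $|\theta|\le\eta$ and $\theta(0)=0$. Let $\hbar=t^2\hbar_0$ with $0<|t|\le1/2$. Then
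\[
e_*^\circ=\hbar\int|\nabla u|^2+O(g|t|^4).
\]
Moreover, $\sM^\circ$ is similar to $\operatorname{diag}(\mu_i)+\mathsf B$, by a matrix with condition number at most $C|t|^{-C}$. Here $\mathsf B_{ji}=O(\mu_1|t|)$, and $\mathsf B_{ji}=O(\mu_1|t|^2)$ if the degrees $|i|,|j|$ of $\phi_i,\phi_j$ have the same parity.
\end{lemma}

\begin{proof}
Assign the order $2j+m$ to $\hbar^j$ times a homogeneous polynomial of degree $m$. The maps $\cG_i,\pi_i,\cT$ do not lower the order. By \eqref{Gamma}, the order of $\Gamma(F,G)$ is at least the sum of the orders minus $2$, with equality only for terms without factors $\sigma(y_i)$. Now $S_2$ has order $2$, $\theta\cV$ has order at least $4$, and constants in $R$ do not affect $\cN$. By induction, $\cN(R_j)$ equals $\hbar\int|\nabla u|^2$ plus terms of order at least $3$, and $R_j$ is a constant plus such terms. The first claim follows from \eqref{disc} and Cauchy's estimates.

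It also follows that $\cP$ does not lower the order. Its order-preserving part is
\[
2\hbar\sum_pp^2\hat u(p)\,\frac{\partial^2}{\partial\sigma_p\,\partial\sigma_{-p}},
\]
which deletes a pair of factors from a monomial. By induction in \eqref{iter2}, $U_i$ has order at least $|i|$, and $t^{|j|-|i|}\sM^\circ_{ji}$ is analytic in $t$. Its value at $t=0$ is $\mu_i\delta_{ij}$ unless $\phi_j$ arises from $\phi_i$ by deleting pairs, and in that case $\mu_i-\mu_j\ge\mu_1$. By \eqref{disc} on $|t|=1$, these entries are $O(\mu_1)$ on the unit disc. So the matrix at $t=0$ is diagonalized by a bounded unitriangular matrix that preserves the parity. Entries between equal parities are even in $t$, and the Schwarz lemma concludes the proof.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{GP}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{univ}, replacing $v$ by $\beta(b)\varrho_r$ changes the relevant eigenvalues by $O(N^{-4})$. Since $b\ge1/(4\pi N)$, this is smaller than all stated errors. We take $g=4\pi Nb$ and $1+\theta(\hbar)=\beta(g\hbar/4\pi)/(g\hbar)$. By \eqref{beta}, Lemma \ref{taylor} applies. Part b) is Proposition \ref{comp} with $\ell=\lfloor(b+\mu_k/N)^{-1/A_3}\rfloor$, which is admissible if $A\ge3A_3$.

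For a) and c) we take $\ell=\lceil\log N\rceil^2$, so that $t^2=4\pi b\eta^{-8}$. Proposition \ref{comp} and Lemma \ref{taylor} give
\[
E_N=\tfrac\beta2N(N-1)-\tfrac12\sum_{p\in\Lambda_+^*}(p^2+g-\eps(p))\hat\varrho(rp)^2+O(N^2b^3\eta^{-16}).
\]
The definition of $\mathfrak e$ implies $\sum_p\hat\varrho(rp)^2/p^2=(\ell-c_\varrho)/2\pi+\mathfrak e+\fo$. Also, $\eps(p)-p^2-g+g^2/2p^2=O(g^3|p|^{-4})$. So the second term equals $e_{\rm Bog}(g)-2\pi N^2b^2(\ell-c_\varrho)+\fo$. By \eqref{beta}, the terms containing $\ell-c_\varrho$ cancel up to $O(N^2b^3\ell^2)$, which proves a).

By Proposition \ref{ritz}, Lemma \ref{taylor} and Gershgorin's theorem, $\lambda_k=\mu_k+O(\mu_1t)$. Suppose that $\kappa_k\ge C_kt$. Then $\mu_k$ belongs to a group of levels of one parity which is at distance at least $\kappa_k\mu_1/(2d)$ from the other levels. The corresponding diagonal block of $\mathsf B$ is $O(\mu_1t^2)$. Removing the off-diagonal blocks by a similarity $1+O(t/\kappa_k)$ changes it by $O(\mu_1t^2/\kappa_k)$. Hence $\lambda_k=\mu_k+O(\mu_1t^2/\kappa_k)$, which proves c).
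\end{proof}

The logarithms in the Gross--Pitaevskii regime are removed by exploiting that the true eigenvalues do not depend on $\ell$.

\begin{lemma}\label{extract}
Let $(x_N)$ be a sequence. Suppose that for every large integer $\ell$ there is an analytic function $f_\ell$ on $\{|\hbar|\le\ell^{-C}\}$, bounded by $\ell^C$, such that $x_N=f_\ell(1/N)+\fo$ for $\ell^{C'}\le N\le e^{\sqrt\ell}$. Then the Taylor coefficients $a_{j,\ell}$ of $f_\ell$ have limits $a_j$ as $\ell\to\infty$, and $x_N=\sum_{j\le J}a_jN^{-j}+O(N^{-J-1})$ for every $J$.
\end{lemma}

\begin{proof}
Fix $J$ and let $N_1=\lfloor e^{\sqrt\ell}/(J+1)\rfloor$. The polynomial $\sum_{j\le J}(a_{j,\ell+1}-a_{j,\ell})\hbar^j$ is $O(\ell^{C_J}N_1^{-J-1})$ at the points $\hbar=1/(iN_1)$, $1\le i\le J+1$. By interpolation, $a_{j,\ell+1}-a_{j,\ell}=O(\ell^{C_J}N_1^{j-J-1})$. Since $J$ is arbitrary, $a_{j,\ell}$ converges faster than any power of $e^{-\sqrt\ell}$. Now take $\ell=\lceil\log N\rceil^2$ and expand $f_\ell$ to order $J+1$.
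\end{proof}

\begin{proof}[Proof of Theorem \ref{GP}]
a) Here $b=\hbar/(1-\hbar\log\fa)$. We take $g=4\pi$ and $1+\theta(\hbar)=\beta(b)/(4\pi\hbar)$. For $\ell^{C'}\le N\le e^{\sqrt\ell}$, the error in Proposition \ref{univ} is $\fo$. Hence Lemma \ref{extract} applies to $x_N=E_N/N$, with
\[
f_\ell(\hbar)=2\pi(1+\theta(\hbar))(1-\hbar)-e_*^\circ(\hbar,\theta(\hbar)).
\]
This gives the expansion of $E_N$, and Theorem \ref{main} a) identifies its first two terms. By \eqref{beta},
\[
\theta(\hbar)=(\log\fa+\ell-c_\varrho)\hbar+(\log^2\fa+\dots)\hbar^2+O(\hbar^3),
\]
where the dots are affine in $\log\fa$. At $\hbar=0$ the iteration \eqref{iter} produces only terms of degree at least two, so $e_*^\circ(0,\theta)=0$. Therefore $a_{2,\ell}-2\pi\log^2\fa$ is affine in $\log\fa$, and the same is true for its limit $c_1-2\pi\log^2\fa$.

If $p^2=4\pi^2j$, then $\eps(p)=4\pi^{3/2}\sqrt j\sqrt{\pi j+2}$. Since $\pi$ is transcendental, the numbers $\pi j+2$, $j\ge1$, are non-associate primes in the polynomial ring $\overline{\mathbb Q}[\pi]$. So their square roots are linearly independent over $\overline{\mathbb Q}$. A level therefore determines $\sum n_p$, and $\kappa_k>0$ for all $k$.

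Fix a level $\mu>0$, and let $\Pi(\hbar)$ be the Riesz projection of $\sM^\circ$ for the eigenvalues near $\mu$. The argument for Theorem \ref{main} c), now with complex $t$, shows that these eigenvalues are $\mu+O(\hbar/\hbar_0)$ for $|\hbar|\le c\hbar_0$. So $\hbar^{-j}\operatorname{Tr}[(\sM^\circ-\mu)^j\Pi]$ is analytic and bounded by a power of $\ell$. By Proposition \ref{ritz} and Lemma \ref{extract}, every power sum $\sum_{k:\mu_k=\mu}(N(\lambda_k-\mu))^j$ has a complete expansion in $1/N$. In particular, the ordered numbers $N(\lambda_k-\mu)$ converge.

Let $\tau_\ell(\hbar,\theta)$ be the sum of the eigenvalues of $\sM^\circ$ near $\mu$. It is analytic and bounded on a polydisc with radii $\ell^{-C}$. The coefficient of $\hbar$ in $\tau_\ell(\hbar,\theta(\hbar))$ is affine in $\log\fa$, with slope $\partial_\theta\tau_\ell(0,0)$. To compute the slope, take $N=\lfloor e^{\sqrt\ell}\rfloor$, $\theta=N^{-1/4}$ and $N\beta=4\pi(1+\theta)$. Comparing Proposition \ref{ritz} with Theorem \ref{main} c) for this potential gives
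\[
\tau_\ell(0,0)+\theta\,\partial_\theta\tau_\ell(0,0)=\sum_{k:\mu_k=\mu}\mu_k\big|_{g=4\pi(1+\theta)}+O(\ell^CN^{-1/2}).
\]
So the slope converges to $4\pi\,\partial_g\sum\mu_k>0$.

b) Let $v'=v1_{\{|x|\le e^{-N/2}\}}$. Its scattering length is $e^{-N}(\fa+o(1))$, so by Theorem \ref{main} the claim holds for the corresponding Hamiltonian $H_N'\le H_N$. Moreover
\[
\int_{|x|>e^{-N/2}}v=\int_{|x|>e^{N/2}}V=o(N^{-2}).
\]
Let $\psi$ be the $k$-th normalized eigenfunction of $H_N'$, and put $\rho(x)=\|\psi(x,\cdot)\|^2$. Testing the eigenvalue equation with $\psi$ times a non-negative function of $x_1$ gives $-\Delta\rho\le2(E_N'+\lambda_k'-E_{N-1}')\rho$, where $E'_{N-1}$ refers to the same potential $v'$. By Theorem \ref{main} the bracket is bounded. Hence $\rho\le C_ke^{\Delta}\rho\le C_k$. On the span of the first $k+1$ eigenfunctions, $H_N-H_N'$ thus has expectation $o(1)$. The min-max principle concludes the proof.
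\end{proof}

\appendix

\section{Proof of Proposition \ref{univ}}\label{app:univ}

We begin with two particles. After separating the total momentum, we have to consider $\mathsf h=-2\Delta+v$ on $Q_1$, with periodic or antiperiodic conditions in each direction. In the presence of a hard core, resolvents and semigroups are extended by zero. Let $G=(1-2\Delta)^{-1}$. Near the origin, its kernel $G(x,0)$ equals $-\frac1{4\pi}\log|x|$ plus a function in $H^2$.

Given $F\in L^2$, there is a unique number $q$ such that $\phi=GF-4\pi qG(\cdot,0)$ satisfies
\[
\phi=q\log(|x|/a)+\psi\quad\text{on }\{|x|\le1/4\},\qquad\psi(0)=0 .
\]
We have $|q|\le Cb\|F\|$ and $\|\psi\|_{H^2}\le C\|F\|$, and $\phi$ depends on $v$ only through $a$. Let $f$ be the scattering solution, so that $0\le f\le1/b$ for $|x|\le R$. Let $\chi$ be a smooth cutoff on the scale $R$, equal to $1$ for $|x|\le R$ and to $0$ for $|x|\ge2R$. The function $\phi_v=\phi+q(f-\log(|x|/a))-\chi\psi$ lies in the form domain, and
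\[
(\mathsf h+1)\phi_v-F=\phi_v-\phi+2\Delta(\chi\psi).
\]
Here $\|\phi_v-\phi\|\le CR\|F\|$. Since $H^2\subset W^{1,4}\subset C^{1/2}$, also $\|\nabla(\chi\psi)\|\le CR^{1/2}\|F\|$. Hence $\|(\mathsf h+1)^{-1}F-\phi\|\le CR^{1/2}\|F\|$. The resolvents for $v$ and $v'$ thus differ by $O(R^{1/2})$. A contour integral gives
\begin{equation}\label{two}
\|e^{-t\mathsf h}-e^{-t\mathsf h'}\|\le CR^{1/2}/t,\qquad0<t\le1 .
\end{equation}

Now let $\psi$ be normalized and in the spectral subspace $H_N\le\Theta:=2N^2$. Then $\psi=e^{-H_N/\Theta}\psi'$ with $\|\psi'\|\le e$, so $|\psi|\le e^{\Delta/\Theta}|\psi'|$. It follows that $\|\psi(x_1,\dots,x_j,\cdot)\|^2\le C\Theta^4$ for $j\le4$. Let $X_t$ be the Brownian motion generated by $\Delta$, with $X_0$ uniform. For each pair $\mathsf p=\{i,j\}$, put $\zeta_{\mathsf p}=1-\exp(-\int_0^tv(x_i-x_j))\in[0,1]$. The Feynman--Kac formula reads
\[
\av{\psi,e^{-tH_N}\psi}=\bE\Big[\overline{\psi(X_0)}\psi(X_t)\prod_{\mathsf p}(1-\zeta_{\mathsf p})\Big].
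\]
The product differs from $1-\sum\zeta_{\mathsf p}$ by at most $\sum_{\mathsf p\ne\mathsf p'}\zeta_{\mathsf p}\zeta_{\mathsf p'}$. The initial relative positions of two distinct pairs are independent and uniform, so $\bE\zeta_{\mathsf p}\zeta_{\mathsf p'}\le C(R^2+t)^2$. Conditioning on the paths of the particles involved, we bound the contribution of this error by $CN^4\Theta^4(R^2+t)^2$. The same holds for $v'$, with the same $\psi$. The terms linear in $\zeta_{\mathsf p}$ are compared by \eqref{two}. With $t=R^{1/6}$ we obtain
\[
|\av{\psi,(e^{-tH_N}-e^{-tH_N'})\psi}|\le CN^{12}t^2 .
\]
By the min-max principle, the $k$-th eigenvalue of $H_N'$ exceeds that of $H_N$ by at most $CN^{12}t$. Exchanging $v$ and $v'$ completes the proof. \qed

\section{Proof of Proposition \ref{barrier}}\label{app:barrier}

Only the order of magnitude of $g$ matters here, so we take $g=N\beta$. Put $K=\eta^{-24}$, $\delta=K^{-3}$ and $d=\delta\xi$. Let $Q$ be a square, and let $0\le\ph\le e^{C\ell}/|Q|$ with $\int\ph\le2$. H\"older's inequality and the Sobolev inequality with exponent $\ell$, whose constant is $O(\sqrt\ell)$, give
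\begin{equation}\label{log}
\int_Q\ph\,|f-f_Q|^2\le C\ell\int_Q|\nabla f|^2 ,
\end{equation}
where $f_Q$ is the mean of $f$.

\smallskip
\emph{Step 1: a local lower bound.} We use the cell method of \cite{LY} to show that, as Neumann forms for $n\le N$ particles in $Q_d$,
\begin{equation}\label{LY}
\delta\sum_j(-\Delta_j)+\sum_{i\ne j}v(x_i-x_j)\ge(1-3\delta)\beta d^{-2}n(n-1).
\end{equation}
Let $j_0=8/\delta$, and let $q\ge1$ be the smallest integer with $\bar\jmath:=n/q^2\le j_0/2$. Then $q=1$ or $q^2\le\delta n$. Divide $Q_d$ into $q^2$ Neumann squares. For two particles in one of them, \eqref{log} in $x_1$ and the Poincar\'e inequality in $x_2$ give
\[
v\ge\beta'-C\delta^{-1}\beta\ell\,(-\Delta_1-\Delta_2),\qquad\beta'=(1-2\delta)\beta q^2/d^2 .
\]
If the square contains $j>j_0$ particles, we first reduce the interaction by the factor $(j_0-1)/(j-1)$. Since $\beta\ell\ll\delta^3$, the energy of $j$ particles is at least $\beta'j(\min\{j,j_0\}-1)\ge\beta'(2\bar\jmath j-\bar\jmath^2-j)$. Summing over the squares gives $\beta'n(\bar\jmath-1)$, which proves \eqref{LY}.

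\smallskip
\emph{Step 2: the local energy in an external potential.} Let $\ph=s^{-2}\ph_c^\pm$ and $U=\pm\delta\ell^{-1}\ph$, with independent signs. Let $\Psi>0$ be the normalized ground state of $H_N+\sum U(x_j)$. It is also the ground state without the symmetry restriction. Write $\bE$ for expectations in $\Psi^2$, and define
\[
\rho(x)=\|\Psi(x,\cdot)\|^2,\qquad\st(x)=\|\nabla_x\Psi(x,\cdot)\|^2,\qquad\sv(x)=\Big\langle\Psi(x,\cdot),\sum_{j\ge2}v(x-x_j)\Psi(x,\cdot)\Big\rangle .
\]
Let $\nu(x)=(Nd^2)^{-1}\#\{j:x_j\in x+Q_d\}$ and $\mathsf q=\bE(\nu-1)^2$. We regard all these as periodic functions on $\bR^2$. For $D\ge\xi$, let $\av{\cdot}_D$ be the average against the probability density $\chi$ proportional to $\exp(-\sqrt{1+|x-x_0|^2/D^2})$. All bounds will be uniform in $x_0$.

Apply \eqref{LY} to the squares $x+Q_d$. Since $\chi$ changes by a factor $1+O(\delta)$ on the scale $d$, and $Nd^2\ge1/\delta$,
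\begin{equation}\label{self}
\av{\delta\st+\sv}_D\ge(1-C\delta)g\av{\bE\nu^2}_D-C\delta g .
\end{equation}
Next, apply \eqref{log} to $\sqrt\rho$ on squares of side $\xi$, using $|\nabla\sqrt\rho|^2\le\st$. This gives $\av{|U|\rho}_D\le C\delta\av{\st+g\rho}_D$, and the same for all translates of $U$.

Adding a particle in the constant state costs an energy at most $g+\delta$. As in \cite{HO}, the eigenvalue equation therefore implies $\frac12\Delta\rho\ge\st+\sv+(U-g-\delta)\rho$. We average this inequality. We have $|\Delta\chi|\le Cg\chi$ and $\int\Delta\chi=0$, and replacing $\rho$ by $\bE\nu$ costs $C\delta g\av\rho_D\le C\delta g(1+\av{\mathsf q}_D)$. With \eqref{self} and $\nu^2-\nu=(\nu-1)^2+(\nu-1)$ we obtain
\begin{equation}\label{kin}
\av{\st}_D+g\av{\mathsf q}_D\le Cg\big(\av{\mathsf q}_D^{1/2}+\delta\big).
\end{equation}
In particular, $\av{\mathsf q}_D$, $\av\rho_D$ and $\av{\st}_D/g$ are bounded.

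\smallskip
\emph{Step 3: comparison with translates.} We use an identity of the type introduced by Brezis and Oswald \cite{BO}. Let $W=U(x_1)+\sum_{j\ge2}v(x_1-x_j)$. Let $\mathsf K\ge0$ be the Hamiltonian minus its ground state energy, on $L^2(\Lambda^N)$. A subscript $z$ denotes translation of $x_1$ by $z$. Then $\mathsf K+\mathsf K_z\ge0$, and
\[
(\mathsf K+\mathsf K_z)(\Psi_z-\Psi)=-(W_z-W)(\Psi_z+\Psi).
\]
Apply the IMS formula with the square root of the periodization of $\chi(x_1)$. This gives
\[
\Big\langle\int(W_z-W)(\Psi_z^2-\Psi^2)\,dx_2\cdots dx_N\Big\rangle_D\le CD^{-2}\av{\|\Psi_z-\Psi\|^2}_D\le CD^{-2}\min\Big\{1,|z|^2\sup_{x_0}\av{\st}_D\Big\}.
\]
Average over $z=z_0+z_1-z_2$, with $z_1,z_2$ uniform in $Q_d$. The terms containing $U$ are $O(\delta g)$. By \eqref{self}, the two diagonal terms containing $v$ add up to at least $g\av{\bE\nu^2+\bE\nu(\cdot+z_0)^2}_D-C\delta g$. In the two cross terms, $v$ is convolved with the law of $z_1-z_2$, and becomes $\beta d^{-4}1_{Q_d}*1_{Q_d}+\fo$. So each of them is at most $g\av{\bE\nu\,\nu(\cdot+z_0)}_D+C\delta g$ in size. Hence
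\begin{equation}\label{diff}
\av{\bE|\nu(\cdot+z_0)-\nu|^2}_D\le C\frac{\xi^2}{D^2}\min\Big\{1,(|z_0|+2d)^2\sup_{x_0}\av{\st}_D\Big\}+C\delta .
\end{equation}

Average \eqref{diff} over $z_0\in\Lambda$ and use $\int_\Lambda\nu=1$. This gives $\av{\mathsf q}_D\le C\xi^2/D^2$ for $D\le K\xi$. By \eqref{kin}, $\av{\st}_{K\xi}\le Cg/K$. For $D=K\xi$ and $|z_0|\le K^{1/4}\xi$, the right side of \eqref{diff} is therefore at most $CK^{-5/2}$. Since $\av\cdot_\xi\le CK^2\av\cdot_{K\xi}$ on non-negative functions, averaging over these $z_0$ gives
\[
\av{\mathsf q}_\xi\le CK^{-1/2}+C\av{\mathsf q}_{K^{1/4}\xi}\le CK^{-1/2}.
\]
By \eqref{kin} again, $\av{\st}_\xi\le CgK^{-1/4}$. On any square of side $2\xi$ we thus have $\int|\nabla\sqrt\rho|^2\le CK^{-1/4}$. Also, the mean of $\bE\nu$ over the concentric square of side $\xi$ is $1+O(K^{-1/4})$, and this mean is the integral of $\rho$ against a probability density bounded by $\xi^{-2}$. Apply \eqref{log} to $\sqrt\rho$, with this density and with $\ph$. Since $\int\ph=1+O(\eta^2)$ and $\sqrt\ell K^{-1/8}\le\eta^2$, we conclude that
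\begin{equation}\label{dens}
\int\ph\rho=1+O(\eta^2).
\end{equation}

\smallskip
\emph{Step 4: conclusion.} The ground state energy of $H_N+\sum U(x_j)$ is at least $E_N+N\int U\rho$. Enumerate the functions $\pm(M^{-1}\sum_j\ph_c^\pm(x_j)-1)$ as $\Sigma_i$, so that $\Sigma=\max_i\Sigma_i$. By \eqref{dens},
\[
H_N-E_N\ge\delta\ell^{-1}N(\Sigma_i-C\eta^2)\qquad\text{for every }i .
\]
Use the IMS formula with $\chi_i^2=e^{\ell\Sigma_i/\eta^2}/\sum_je^{\ell\Sigma_j/\eta^2}$. We have $\sum\chi_i^2\Sigma_i\ge\Sigma-\eta^2$ and $\sum|\nabla\chi_i|^2\le C\ell^2\eta^{-8}(1+\Sigma)N/M^2$. By the choice of $A_2$,
\[
H_N-E_N\ge\tfrac12\delta\ell^{-1}N(\Sigma-C\eta^2).
\]
On $\{\Sigma\ge\eta\}$ the right side exceeds $N/M=s^{-2}$. \qed

\end{document}
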